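\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{situ}[equation]{Situation}
\newtheorem{hypo}[equation]{Hypothesis}
\newtheorem{rema}[equation]{Remark}
\newtheorem{exem}[equation]{Example}
\def\A{\mathbf A}\def\R{\mathbf R}\def\Q{\mathbf Q}\def\Z{\mathbf Z}
\def\PP{\mathbf P}\def\bh{\mathbf h}\def\bt{\mathbf t}\def\bs{\mathbf s}
\def\oo{\mathfrak o}\def\mm{\mathfrak m}\def\NN{\mathrm N_1}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\cV{\mathcal V}\def\eps{\varepsilon}
\def\pa#1{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\GL}{GL}
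\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Manin's conjecture for compactified torsors]
{Manin's conjecture for compactified torsors under reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

The subject of this paper is the behaviour of Manin's conjecture in locally
trivial fibrations whose structure group is not commutative.

Let $Y$ be a smooth projective variety over a number field $F$, of Picard rank
$r_Y$, and let $H_Y$ be an anticanonical height. When $-K_Y$ is sufficiently
positive, one expects that for a suitable set $U$ of rational points
\[\tag{$*$}
\#\{y\in U\,;\,H_Y(y)\le H\}\sim c(Y)\,H(\log H)^{r_Y-1},\qquad H\to+\infty,
\]
where $c(Y)$ is Peyre's constant (\cite{FMT,BM,Pe1}). Known cases include flag
varieties~\cite{FMT,Pe1}, toric varieties~\cite{BT}, wonderful compactifications
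of adjoint groups~\cite{STT,GMO}, and the compactifications of groups and
homogeneous spaces in the recent paper~\cite{TTT}.

Chambert-Loir and Tschinkel~\cite{CLT1} proposed to test $(*)$ on twisted
products $Y=\cT\times^GX$, where $\cT$ is a $G$-torsor over a variety $B$ and
$X$ is a $G$-variety. They showed that the height on the fibre above $b\in B(F)$
is the height of $X$, twisted by the class of the arithmetic torsor $\cT_b$. This
class is a point $g_b$ of a double quotient $K\backslash G(\A)/G(F)$. If $G$ is a
split torus, the heights of $b$ determine $g_b$ up to a bounded error, and they
proved $(*)$ for toric bundles under analytic hypotheses on the
base~\cite{CLT2}, extending~\cite{ST}. For other split reductive groups the
double quotient has cusps. The number of points in a fibre depends on the depth
of $g_b$ in the cusps, and the heights of $b$ do not determine this depth. To our
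knowledge, the other twisted products studied so far come from homogeneous torsors
over flag varieties (\cite{St}, \cite[\S42]{TTT}).

\medskip
We treat all split reductive groups and make no assumption of homogeneity or
stability on the torsor.

\begin{main}
Let $G\ne1$ be a split connected reductive group over $F$ and $X$ a smooth
projective $G\times G$-equivariant compactification of $G$. Let $B$ be a split
flag variety or a smooth projective split toric variety, of positive dimension,
and $B^\circ$ its open orbit. Let $\cT\to B$ be any $G$-torsor which is locally
trivial for the Zariski topology, and let $Y=\cT\times^GX$.

Then, for every adelic metric on $-K_Y$, formula $(*)$ holds with Peyre's
constant for the set of rational points of the open subset $\cT|_{B^\circ}$ of
$Y$. These points are equidistributed in $Y(\A)$ for the Tamagawa measure.
\end{main}

For instance, $(*)$ holds for the projective bundle $\PP(\cE^{\oplus n})$,
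for every vector bundle $\cE$ of rank $n$ on a projective space. In general these
varieties have moduli, and no algebraic group acts on them with a dense orbit.

The proof has two parts. In \S\ref{sec:fibre} we count the points of $G(F)$ for a
height twisted by an arbitrary $g\in G(\A)$. There are no points if the
instability of $g$ exceeds the allowed height, and we find the expected number as
soon as the opposite inequality holds with a large margin. This leads in
\S\ref{sec:ascent} to an ascent theorem over any base $B$ which satisfies a
logarithmic form of Peyre's conjecture (Theorem~\ref{theo:ascent}). The order of
magnitude in $(*)$ is then correct for all torsors. The conjecture itself ascends
for all torsors \emph{if and only if}, for every vector bundle on $B$, almost no
fibre has a vector much shorter than the Harder--Narasimhan filtration predicts.

In \S\ref{sec:slopes} we prove this last property for flag varieties and toric
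varieties. It concerns the slopes introduced in this subject by Peyre~\cite{Pe2},
and its geometric counterparts are the restriction theorems of~\cite{MR,LR}. If
many translates of a point carry a short vector, Siegel's lemma interpolates
these vectors by a short polynomial section. Such sections form a homogeneous
bundle, to which the non-divergence theorem of Kleinbock and Margulis~\cite{KM}
applies.

Several tools come from earlier work. Counting by smoothing and mixing goes back
to~\cite{DRS,EM}, and to~\cite{GMO} in the adelic setting. The use of all heights
at once is due to Peyre~\cite{Pe2}. The volume computation of \S\ref{ss:volumes}
uses the same device as \cite[\S3]{TTT}. That paper also needs a bound for depth
in the cusps, in a different situation, and obtains it with a height inequality
of Vojta's type. The cone of directions in which horospheres do not diverge, used
in \S\ref{ss:count}, was determined in~\cite{MS}.

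We obtain no error term, and we only consider anticanonical heights. Nor do we
treat arbitrary fibres: the universal hypersurface of given degree is a
projective bundle over $\PP^n$, so that the general case involves counting points
on all hypersurfaces.

\section*{Notations and conventions}

The field $F$ has degree $d$, ring of integers $\oo$ and ad\`ele ring $\A$. The
absolute value $|\cdot|_v$ is the module of $F_v$, and $|\cdot|$ is the id\`elic
norm. At a finite place, $\varpi_v$ is a uniformizer and $q_v=|\varpi_v|_v^{-1}$.
A finite place is \emph{good} if it lies outside a sufficiently large finite set,
so that all our objects and their metrics come from smooth models over $\oo_v$.

Each $F$-vector space $V$ is given a basis, hence a lattice $V(\oo)$ and maximum
norms $\|\cdot\|_v$, with product $\|\cdot\|$. For a subspace $M\subset V$ and
$g\in\GL(V)(\A)$ we put
\[\ell(g,M)=\min_{0\ne w\in M}\log\|gw\|,\qquad \ell(M)=\ell(1,M).\]
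If $g\in\GL(V)(F_\infty)$, Minkowski's theorem gives
$\ell(g,M)=d\log\lambda_1+O_V(1)$, where $\lambda_1$ is the first minimum of the
Euclidean lattice $g(M\cap V(\oo))$. For a vector bundle $\cE$ on a projective
variety, an adelic metric defines $\ell(\cE_b)$ in the same way, and another
metric changes it by $O(1)$. We write $\PP(\cE)$ for the bundle of lines in~$\cE$.

Let $W$ be a smooth projective geometrically integral variety with
$\mathrm H^1(\cO_W)=\mathrm H^2(\cO_W)=0$, torsion-free geometric Picard group,
and $-K_W$ big. The space $\NN(W)=\Hom(\Pic W,\R)$, of dimension $r_W$, carries
the Lebesgue measure normalized by $\Hom(\Pic W,\Z)$. The dual of the effective
cone is $C(W)\subset\NN(W)$. Adelic metrics on a basis of $\Pic W$ give a
logarithmic height $\bh_W:W(F)\to\NN(W)$. A metric on $-K_W$ gives a height $H_W$
and Peyre's Tamagawa measure $\tau_W$ on $W(\A)$, in which we include the leading
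coefficient of the $L$-function of the Picard group. The volume of the slice
$\pa{-K_W,\cdot}=1$ of $C(W)$, for the quotient measure, is $\alpha(W)$. If $W$ is
rational over $F$, then $c(W)=\alpha(W)\tau_W(1)$.

\section{Compactified torsors}

\subsection{The fibre}

\begin{situ}
Let $G\neq1$ be a split connected reductive group, $T$ a split maximal torus,
$TN$ a Borel subgroup, and $K=\prod K_v$ a standard maximal compact subgroup of
$G(\A)$, with $K_v=G(\oo_v)$ at the finite places. Let $X$ be a smooth projective
$G\times G$-variety containing $G$ as its open orbit.
\end{situ}

For a dominant weight $\omega$, let $V_\omega$ be the simple module with highest
weight vector $v_\omega$. The coefficients of $x\mapsto x^{-1}|V_\omega$ span a
simple $G\times G$-module, and $\bar F[G]$ is the direct sum of these pairwise
non-isomorphic modules. The valuation of a geometric component of the divisor
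$X\setminus G$ is $G\times G$-invariant. It is therefore constant on the non-zero
elements of each summand, and is determined by these constants. In particular the
components $D_1,\dots,D_m$ are defined over $F$.

The order of the pole along $D_i$ is additive in $\omega$, as one sees on the
highest coefficients $c_\omega(x)=\pa{v_\omega^*,x^{-1}v_\omega}$. We write it
$\pa{\omega,e_i}$, where $e_i$ is a cocharacter of $T$, and we put
$D_\omega=\sum\pa{\omega,e_i}D_i$. Thus $x^{-1}$ defines an injection of sheaves
\begin{equation}\label{eq:inj}
V_\omega\otimes\cO_X\longrightarrow V_\omega\otimes\cO_X(D_\omega).
\end{equation}
The image of $v_\omega$ vanishes only on a subset of the boundary which has
codimension at least $2$ in $X$. Fix a finite set $\Omega$ of dominant weights,
disjoint from $X^*(G)$, which together with $X^*(G)$ generates the monoid of
dominant weights. For $\omega\in\Omega$ the class of $D_\omega$ is effective and
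non-zero, since it has several independent sections.

The variety $X$ is rational, so $\Pic X$ is free. There is an exact sequence
\begin{equation}\label{eq:pic}
0\to X^*(G)\to\Z^m\to\Pic X\to\Pic G\to0 .
\end{equation}
Let $p:\R^m\to\mathfrak a=\Hom(X^*(G),\R)$ be the transpose of the first map; its
kernel is $\NN(X)$. The exterior product of a basis of invariant vector fields
has divisor $\sum\kappa_iD_i$. Here $\kappa_i\ge1$, because these fields are
tangent to the boundary.

\begin{lemm}\label{lemm:gen}
The $e_i$ and the coroots generate $X_*(T)$.
\end{lemm}
\begin{proof}
Otherwise there are a prime $l$ and a weight $\omega\notin lX^*(T)$, which we may
take dominant, whose values on the $e_i$ and on the coroots are divisible by $l$.
The multiplicities of the divisor of $c_\omega$ are the $-\pa{\omega,e_i}$ and the
values of $\omega$ on the simple coroots. Since $\Pic X$ is free, $c_\omega$ is a
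constant multiple of an $l$-th power. Restricting to $T$ gives a contradiction.
\end{proof}

Choose adelic metrics on the $\cO(D_i)$, and put
\[\bh_v=(-\log\|1_{D_i}\|_v)_i:G(F_v)\to\R^m,\qquad \bh=\sum_v\bh_v .\]
By averaging, we may assume that $\bh_v$ is left $K_v$-invariant. At good places
it is bi-invariant. As $X^*(G)$ is a direct summand of $\Z^m$, we may also assume
that $\pa{\chi,p(\bh_v(x))}=-\log|\chi(x)|_v$ for $\chi\in X^*(G)$. The
coordinates of $\bh$ are bounded below. The function $\bh(yxy')-\bh(x)$ extends
continuously to $x\in X(\A)$. Hence, \emph{uniformly in $x$, it is bounded for
$y,y'$ in a compact set, and tends to $0$ as $y,y'\to1$}. We shall use this
without further mention. The measure $\tau_X$ is defined by the resulting metric
on $-K_X=\sum\kappa_iD_i$.

Let $Z$ be the union of the singular locus of the boundary and of the zero loci
of the images of the $v_\omega$, $\omega\in\Omega$. Let $(\epsilon_i)$ be the
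standard basis of $\R^m$. For a good place $v$, let $X_{i,v}$ be the set of
$x\in G(F_v)$ which do not reduce into $Z$ and satisfy
$\bh_v(x)=(\log q_v)\epsilon_i$. Let $\tau_v=e^{-\pa{\kappa,\bh_v}}dx_v$, where
$K_v$ has Haar measure $1$.

\begin{lemm}\label{lemm:local}
We have $X_{i,v}\subset K_ve_i(\varpi_v)K_v$ and
$\tau_v(X_{i,v})=q_v^{-1}+O(q_v^{-3/2})$. The complement of
$K_v\cup\bigcup_iX_{i,v}$ has mass $O(q_v^{-2})$.
\end{lemm}
\begin{proof}
If $x\in K_v\lambda(\varpi_v)K_v$ with $\lambda$ dominant, the operator norm of
$x^{-1}$ on $V_\omega$ is $q_v^{\pa{\omega,\lambda}}$. If $x\in X_{i,v}$ and
$\omega\in\Omega\cup X^*(G)$, this norm is $q_v^{\pa{\omega,e_i}}$. Hence
$\lambda=e_i$. All residue classes of $X(F_v)$ have the same mass for $\tau_v$,
so the estimates follow from the Lang--Weil bounds.
\end{proof}

\subsection{Heights on the twisted product}

\begin{situ}
Let $B$ be a variety of positive dimension satisfying the conditions imposed on
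$W$ in the conventions. Let $\cT\to B$ be a right $G$-torsor, locally trivial for
the Zariski topology, and let $\pi:Y=\cT\times^GX\to B$.
\end{situ}

The group $G$ acts on $Y$ on the right, and $\cT$ is open in $Y$. We still write
$D_i$ and $D_\omega$ for the induced divisors on $Y$, and we put
$\cV_\omega=\cT\times^GV_\omega$. We recall the constructions
of~\cite[\S2]{CLT1}. We have $-K_Y=\sum\kappa_iD_i-\pi^*K_B$, and restriction to
the generic fibre gives an exact sequence
\[0\to\Pic B\to\Pic Y\to\Pic X\to0.\]
By evaluating on the $D_i$ and on $\Pic B$, we identify $\NN(Y)$ with a subspace
of $\R^m\times\NN(B)$, whose elements are written $(\bt,\beta)$. On $C(Y)$ we have
$t_i\ge0$ and $\beta\in C(B)$. So $-K_Y$ is positive on $C(Y)\setminus\{0\}$,
which means that it is big.

Give $\cT$ the structure of an adelic torsor \cite[\S1.1]{CLT1}. This provides a
compact subset of $\cT(\A)$ meeting each fibre in one $K$-orbit; we call its
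elements \emph{frames}. A frame $\sigma$ gives an isomorphism $\iota_\sigma$ from
$X(\A)$ to a fibre of $Y(\A)\to B(\A)$, and the metrics of $X$ are transported by
these maps. For $b\in B(F)$ choose a frame $\sigma$ above $b$, and write a
rational point of $\cT_b$ as $\sigma g_b$. The points of $\cT_b(F)$ are then the
$y=\sigma g_b\gamma$ with $\gamma\in G(F)$, and
\begin{equation}\label{eq:heights}
\begin{gathered}
H_Y(y)=e^{\pa{\kappa,\bh(g_b\gamma)}}H_B(b),\qquad
\bh_Y(y)=(\bh(g_b\gamma),\bh_B(b))+O(1),\\
\ell(\cV_{\omega,b})=\ell(g_b,V_\omega)+O(1).
\end{gathered}
\end{equation}
A measure $\nu$ on $B(\A)$ defines a measure on $Y(\A)$ by
$\nu_Y(\psi)=\int\tau_X(\psi\circ\iota_\sigma)\,d\nu(b)$. If $\nu=\tau_B$, then
$\nu_Y=\tau_Y$ \cite[\S2.5]{CLT1}.

\subsection{Hypotheses on the base}

Fix a subset $U\subset B(F)$ and a non-zero finite measure $\nu$ on $B(\A)$,
absolutely continuous with respect to $\tau_B$. The first hypothesis is a
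logarithmic average of Peyre's conjecture with all the heights~\cite{Pe2}.

\begin{hypo}[P]
We have $|\bh_B(b)|\ll1+\log^+H_B(b)$ on $U$. For all $\psi\in C(B(\A))$ and
$\Theta\in C_c(\NN(B))$,
\[\lim_{L\to\infty}L^{-r_B}\sum_{b\in U}\frac{\psi(b)}{H_B(b)}\,
\Theta\Big(\frac{\bh_B(b)}L\Big)=\nu(\psi)\int_{C(B)}\Theta .\]
\end{hypo}

A subset of $U$ is \emph{negligible} if its contribution to these expressions
always tends to $0$. Under (P), the points of a proper Zariski closed subset form
a negligible set. Call a closed cone \emph{inner} if its non-zero elements are
interior to $C(B)$. Under (P), every non-negligible set has a non-negligible
subset whose heights lie in an inner cone.

For a vector bundle $\cE\neq0$ on $B$, the maximal slope with respect to $\beta$ is
\[\mu(\cE,\beta)=\sup_{0\ne\cF\subset\cE}\frac{\pa{\det\cF,\beta}}{\rk\cF},\]
where $\cF$ runs through the coherent subsheaves. This function of $\beta$ is
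convex, homogeneous, and finite on $C(B)$. So it is Lipschitz on inner cones.

\begin{hypo}[HN]
For every vector bundle $\cE\ne0$ on $B$ and every $\eps>0$, the set of $b\in U$
such that
\begin{equation}\label{eq:bad}
\ell(\cE_b)<-\mu(\cE,\bh_B(b))-\eps|\bh_B(b)|
\end{equation}
is negligible.
\end{hypo}

This condition on $\cE$ is unchanged if $\cE$ is tensored by a line bundle. Let
$U_Y$ be the set of points of $\cT(F)$ above $U$.

\begin{theo}\label{theo:ascent}
Assume that $(B,U,\nu)$ satisfies \textup{(P)}.

\textup{a)} The number of $y\in U_Y$ with $H_Y(y)\le H$ is
$\asymp H(\log H)^{r_Y-1}$.

\textup{b)} If \textup{(HN)} holds, then $(Y,U_Y,\nu_Y)$ satisfies \textup{(P)},
and for $\psi\in C(Y(\A))$,
\[\sum_{y\in U_Y,\ H_Y(y)\le H}\psi(y)
=\big(\alpha(Y)\nu_Y(\psi)+o(1)\big)H(\log H)^{r_Y-1}.\]

\textup{c)} Conversely, if $(Y,U_Y,\nu_Y)$ satisfies \textup{(P)} for all $G$, $X$
and $\cT$, then \textup{(HN)} holds.
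\end{theo}

\begin{theo}\label{theo:bases}
Split flag varieties and smooth projective split toric varieties satisfy
\textup{(P)} and \textup{(HN)}, with $U=B^\circ(F)$ and $\nu=\tau_B$.
\end{theo}

In these two cases $Y$ is rational, so the theorem of the introduction follows
for the height~\eqref{eq:heights}. Any other metric multiplies this height by a
positive continuous function on $Y(\A)$ and divides $\tau_Y$ by the same function.
The general case therefore follows from b) by a partition of unity.

\section{Twisted heights on a reductive group}\label{sec:fibre}

\subsection{Non-divergence}

We use the following case of \cite[Theorem~5.2]{KM}.
\emph{Let $\Lambda$ be a free $\Z$-module of finite rank, and let $\phi(t)$,
$t\in\R^n$, be injective linear maps from $\Lambda_\R$ to a Euclidean space which
depend polynomially on $t$. Suppose that for every non-zero subgroup
$\Delta\subset\Lambda$, the supremum of the covolume of $\phi(t)\Delta$ on a given
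ball is at least $c>0$. Then the proportion of $t$ in this ball for which
$\lambda_1(\phi(t)\Lambda)<\eps$ tends to $0$ with $\eps$, at a rate depending only
on $c$, the degree and the dimensions.}

Let $0\ne M\subset V$ be $F$-vector spaces, and $u:\mathbb A^n\to\GL(V)$ a
morphism. Give real weights $\xi$ to the basis vectors of $V$ and real weights
$\beta$ to the coordinates of $\mathbb A^n$. Viewing them as diagonal matrices,
put
\[\phi(t)=e^{\xi/d}\,u(e^{\beta/d}t),\qquad t\in F_\infty^n.\]
A basis of $\oo$ splits each coordinate into $d$ rational coordinates, to which
we give the same weight. For a $\Q$-subspace $W\subset M$, let $\deg W$ be the
largest total weight of a term of the polynomial $t\mapsto u(t)\det_\Q W$. Let
$\theta$ be the minimum of $\deg W/\dim_\Q W$ for $W\neq0$.

\begin{lemm}\label{lemm:nondiv}
\textup{a)} In any fixed ball of $F_\infty^n$, the measure of the set where
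$\ell(\phi(t),M)<\theta-R$ tends to $0$ as $R\to\infty$, uniformly in the weights.

\textup{b)} There is an $F$-subspace $W_0\ne0$ of $M$, stable under every
automorphism of $M$ which preserves $\deg$, such that $\theta\dim_FW_0$ is the
largest weight of a term of $u(t)\det_FW_0$.
\end{lemm}
\begin{proof}
Let $\Delta$ be a subgroup of $\Lambda=M\cap V(\oo)$ spanning $W$. The coefficients
of $u(t)\det\Delta$ are rational with bounded denominators. So
$\phi(t)\det\Delta$ has a coefficient $\gg e^{\deg W/d}$, and the theorem applies
to $e^{-\theta/d}\phi$ with a constant $c$ independent of the weights. This
proves a).

Multiply all weights by $ds$ and let $s\to\infty$. For generic $t$, the
exponential growth rate of the covolume of $\phi(t)\Delta$ is $\deg W$. The usual
inequality between covolumes gives
\[\deg(W+W')+\deg(W\cap W')\le\deg W+\deg W'.\]
Hence the subspaces with $\deg W=\theta\dim_\Q W$ are closed under sums. The
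largest one, $W_0$, is stable under all automorphisms preserving $\deg$. These
include the scalars of $F^\times$, which commute with $\phi(t)$. For an
$F$-subspace the covolume is comparable to
$\prod_{v\mid\infty}\|\phi(t)\det_FW\|_v$, whence the last assertion.
\end{proof}

\begin{coro}\label{coro:nondiv}
Let $P\supset T$ be a parabolic subgroup of a split reductive group, and $J$ the
subgroup generated by the root subgroups of $P$. Assume that $P$ is a Borel
subgroup, or that the group is semisimple and simply connected. Let $M\neq0$ be a
$P$-stable subspace of a representation $V$. For $a\in T(\A)$ put
\[\theta(a)=\min_W\frac{\log|\det(a|W)|}{\dim W},\]
where $W$ runs through the non-zero $P$-stable subspaces of $M$. Then the measure
of the set of $j\in J(\A)/J(F)$ with $\ell(aj,M)<\theta(a)-R$ tends to $0$ as
$R\to\infty$, uniformly in $a$.
\end{coro}
\begin{proof}
Take a basis of weight vectors. Modulo $T(F)$ and a compact set, we may assume
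that $a=e^{\xi/d}$. By strong approximation we may take $j$ in a fundamental domain
for an arithmetic subgroup of $J(F_\infty)$. Let $u$ be a product of root
subgroups which maps $F_\infty^n$ onto $J(F_\infty)$. By Sard's theorem, Haar
measure is absolutely continuous with respect to the image of a Gaussian measure
under $u$. It is therefore enough to treat $j=u(t)$ with $t$ in a fixed ball.

Apply the lemma with $\beta=0$. Then $\deg W$ is the largest weight occurring in
the span of the $J(F)$-orbit of $\det_\Q W$. It is invariant under $J(F)$ and
$T(F)$. So $W_0$ is $P$-stable, and $\theta\ge\theta(a)$.
\end{proof}

\subsection{Adelic volumes}\label{ss:volumes}

Let $dx$ be the Tamagawa measure of $G(\A)$, and put
$\mm=e^{-\pa{\kappa,\bh}}dx$.

\begin{lemm}\label{lemm:volume}
Let $\chi_1,\dots,\chi_m$ be unitary Hecke characters. Let $\psi=\prod\psi_v$ be a
product of bounded measurable functions on the $G(F_v)$. Assume that for almost
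all $v$ we have $|\psi_v|\le1$, $\psi_v=1$ on $K_v$, and $\psi_v=\chi_i(\varpi_v)$
on $X_{i,v}$. For $f\in C_c(\R^m)$, the integral $\int\psi\,f(\bh-\bt)\,d\mm$ is
bounded for $\bt\in\R^m$. As $\min t_i\to\infty$, it tends to $\tau_X(\psi)\int f$
if all $\chi_i$ are trivial, and to $0$ if some $\chi_i$ is non-trivial on the
id\`eles of norm $1$.
\end{lemm}
\begin{proof}
Write $[\bs]$ for the Dirac mass at $\bs$. For $v$ outside a finite set $S$, the
convolution of $(\bh_v)_*(\psi_v\tau_v)$ with the $m$ measures
$[0]-\chi_i(\varpi_v)q_v^{-1}[(\log q_v)\epsilon_i]$ differs from $[0]$ by
$O(q_v^{-3/2})$ in total variation, by Lemma~\ref{lemm:local}. Hence
\[\bh_*(\psi\mm)=\rho*(\rho_1\otimes\dots\otimes\rho_m),\qquad
\rho_i=\sum_{\mathfrak n}\frac{\chi_i(\mathfrak n)}{\mathrm N\mathfrak n}
[\log\mathrm N\mathfrak n],\]
where $\rho$ is a finite complex measure and $\mathfrak n$ runs through the ideals
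prime to $S$. The translates of $\rho_i$ are uniformly bounded on compact sets. By
the Dedekind--Hecke theorem on counting ideals, the translates by $-t_i$ converge
vaguely. The limit is $\operatorname{Res}_{s=1}\zeta_F^S(s)$ times Lebesgue measure
if $\chi_i=1$, and $0$ if $\chi_i$ is non-trivial on the id\`eles of norm $1$. We
conclude by dominated convergence. In the first case the constant is
$\rho(1)(\operatorname{Res}\zeta_F^S)^m$. Since $r_X=m-\rk X^*(G)$, comparison of
the convergence factors shows that it equals $\tau_X(\psi)$.
\end{proof}

For $\omega\in\Omega$, put
$z_\omega(x)=\pa{D_\omega,\bh(x)}-\log\|x^{-1}v_\omega\|$.

\begin{coro}\label{coro:z}
For fixed $R$, the $\mm$-measure of $\{|\bh-\bt|\le R,\ z_\omega>R'\}$ tends to
$0$ when $R'$ and $\min t_i$ tend to infinity.
\end{coro}
\begin{proof}
Up to a constant, $z_\omega$ is a sum $z$ of non-negative local terms, which at
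good places vanish on $K_v$ and on the $X_{i,v}$. By Lemma~\ref{lemm:local} and
Borel--Cantelli, $z$ is finite $\tau_X$-almost everywhere. Apply the lemma to $1$
and to $e^{-\eps z}$. The upper limit of our measure is
$\ll\tau_X(1-e^{-\eps z})$, and this tends to $0$ with $\eps$.
\end{proof}

\subsection{Counting}\label{ss:count}

For $g\in G(\A)$, the heights $\bh(g\gamma)$, $\gamma\in G(F)$, lie in the affine
space $E_g=\bh(g)+\NN(X)$. For $\bt\in E_g$, let $\delta(g,\bt)$ be the smallest of
the numbers
\[t_i\quad(1\le i\le m),\qquad
\pa{D_\omega,\bt}+\ell(g,V_\omega)\quad(\omega\in\Omega).\]
Given $\psi\in C(X(\A))$ and $f\in C_c(\R^m)$, put
\[\cN(g,\bt)=\sum_{\gamma\in G(F)}\psi(g\gamma)\,f(\bh(g\gamma)-\bt)\,
e^{-\pa{\kappa,\bh(g\gamma)}}.\]

\begin{theo}\label{theo:fibre}
For $f$ supported in a fixed compact set, we have
$\cN(g,\bt)\ll\|\psi\|_\infty\|f\|_\infty$, uniformly in $g$ and $\bt$. The sum
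vanishes if $\delta(g,\bt)$ is smaller than a suitable constant, and
\[\cN(g,\bt)\longrightarrow\tau_X(\psi)\int_{\NN(X)}f
\qquad\text{as }\delta(g,\bt)\to+\infty .\]
\end{theo}

By the first assertion, the convergence is uniform on compact families of test
functions with a common support. We write $[G]=G(\A)/G(F)$. The proof uses the
adelic mixing theorem of~\cite{GMO}: \emph{if $G_1$ is simply connected and
absolutely almost simple, the matrix coefficients of functions of mean zero in
$L^2([G_1])$ tend to $0$ at infinity in $G_1(\A)$.}

\begin{proof}
\emph{Step 1: bounds and smoothing.}
Take a compact neighbourhood $O$ of $1$ whose translates $\gamma O$ are disjoint.
Each term of $\cN(g,\bt)$ is $\ll\|\psi\|_\infty\|f\|_\infty\mm(g\gamma O)$, and the
relevant sets $g\gamma O$ lie in a region $|\bh-\bt|\le R$. The upper bound follows
from Lemma~\ref{lemm:volume}. For $0\neq w\in V_\omega$, the map~\eqref{eq:inj} gives
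\[\pa{D_\omega,\bh(g\gamma)}+\log\|gw\|\ge\log\|\gamma^{-1}w\|-O(1)\ge-O(1).\]
As $\bh$ is bounded below, this proves the vanishing.

From now on, limits are taken along a sequence with $\delta(g,\bt)\to\infty$. We
may assume that $\psi$ is a product of local functions at the places of a finite
set $S_0$, outside which all places are good. For a bounded measurable function
$\phi$ on $[G]$, put
\[I(\phi)=\int\psi(x)f(\bh(x)-\bt)\,\phi(x^{-1}g)\,d\mm(x).\]
Let $\phi^1$ be the function on $\mathfrak a$ obtained by averaging $\phi$ over the
fibres of $p\circ\bh:[G]\to\mathfrak a$. We claim that for $\phi\in C_c([G])$,
\begin{equation}\label{eq:claim}
I(\phi)\longrightarrow\tau_X(\psi)\int_{\R^m}f(\bs)\,\phi^1(-p(\bs))\,d\bs .
\end{equation}

This implies the theorem. Take $\phi(y)=\sum_\gamma\phi_0(y\gamma)$, where
$\phi_0\ge0$ has integral $1$ and support near $1$. Then $I(\phi)$ is the average,
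against $\phi_0(y)\,dy$, of the sum $\cN(g,\bt)$ with $g\gamma$ replaced by
$g\gamma y^{-1}$. By the upper bound, $I(\phi)-\cN(g,\bt)$ tends to $0$ uniformly
as the support of $\phi_0$ shrinks. Meanwhile $\phi^1$ tends to the Dirac mass
divided by the Tamagawa number of $G$, which is $\#\Pic G$ because $G$ is
split~\cite{Sa}. By~\eqref{eq:pic}, the measure induced on $\ker p$ by those of
$\R^m$ and $\mathfrak a$ is $\#\Pic G$ times the measure of $\NN(X)$. The two
factors cancel.

\smallskip
\emph{Step 2: no mass escapes into the cusps.}
There is a compact set $\mathcal C\subset G(\A)$ such that every $g$ admits
$a\in T(\A)$ with
\begin{equation}\label{eq:siegel}
g\in\mathcal C\,a\,u\,G(F)\qquad\text{for every }u\in N(\A).
\end{equation}
Indeed, reduction theory~\cite{PR} gives $g\in Ka\,\mathcal C_0\,G(F)$. Here
$\mathcal C_0$ is a compact subset of $TN(\A)$, which we may take to contain a
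fundamental domain for $N(F)$, and $a$ lies in the real split component of
$T(\A)$, with the simple roots bounded above on $a$. The sets
$a\,\mathcal C_0\mathcal C_0^{-1}a^{-1}$ then stay in a compact set, which
proves~\eqref{eq:siegel}. Note that $\log|\omega(a)|\ge\ell(g,V_\omega)-O(1)$. We
enlarge $S_0$ so that the components of $\mathcal C$ outside $S_0$ lie in the $K_v$.

Let $S$ be a finite set of places disjoint from $S_0$, and let $c\in G(F_S)$. Let
$w(c)$ be the $\tau_X$-measure of the condition $x_S\in K_Sc$. Put
\[\mathcal X_c(R)=\{x\in G(\A)\,;\,x_S\in K_Sc,\ |\bh(x)-\bt|\le R\}.\]
Fix $R$ such that $f$ is supported in the ball of radius $R$. Let $\sigma_c$ be the
image in $[G]$ of the restriction of $\mm$ to $\mathcal X_c(R)$, under
$x\mapsto cx^{-1}g$. \emph{Constants are independent of $S$ and $c$ unless
otherwise indicated.} Lemma~\ref{lemm:volume} gives $\limsup\sigma_c(1)\ll w(c)$.

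Let $\mathfrak g$ be the adjoint representation. We show that for every $\eps>0$
there is $R'$ such that $\mathcal Z=\{y\in[G]\,;\,\ell(y,\mathfrak g)\ge-R'\}$
satisfies
\begin{equation}\label{eq:tight}
\limsup\sigma_c([G]\setminus\mathcal Z)\le\eps\,w(c).
\end{equation}
Translating $x$ on the left by an element of $\mathcal C$, we see
from~\eqref{eq:siegel} that, for every $u$, the measure $\sigma_c$ is at most a
constant times the image of $\mm|_{\mathcal X_c(R+O(1))}$ under
$x\mapsto cx^{-1}au$. We average over $u\in N(\A)/N(F)$. If
$cx^{-1}\in Ka'N(\A)$ with $a'\in T(\A)$, then $cx^{-1}au$ is uniformly distributed
on a $K$-translate of $a'aN(\A)/N(F)$. For $\omega\in\Omega$ we have
\[\log|\omega(a'a)|\ge\pa{D_\omega,\bt}+\ell(g,V_\omega)-z_\omega(x)-O_c(1).\]
By Corollary~\ref{coro:z}, this tends to $+\infty$ outside a set of $x$ of mass
$o(1)$. For $\chi\in X^*(G)$ we have $\log|\chi(a'a)|=O_c(1)$.

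Now the determinants of the $TN$-stable subspaces of $\mathfrak g$ form a finite
set of dominant weights. They lie in the root lattice, so those in $X^*(G)$ are
trivial. Thus eventually $\theta(a'a)\ge0$, in the notation of
Corollary~\ref{coro:nondiv} with $P=TN$ and $M=\mathfrak g$. That corollary
gives~\eqref{eq:tight}.

Next, the density of $\sigma_c$ on $\mathcal Z$ is eventually $\ll_\eps w(c)$. Its
value at $y$ is the sum of $e^{-\pa{\kappa,\bh(x)}}$ over the points
$x=g\gamma y^{-1}c$ of $\mathcal X_c(R)$. Fix a compact neighbourhood
$O=O_{S_0}\times\prod_{v\notin S_0}K_v$ of $1$. Each term is
$\ll\mm(g\gamma y^{-1}Oc)$. These sets lie in $\mathcal X_c(R+O(1))$, and they
overlap at most $\#(G(F)\cap y^{-1}OO^{-1}y)$ times. By reduction theory,
$\mathcal Z$ is compact modulo the centre of $G(\A)$, so this number is bounded on
$\mathcal Z$. The assertion follows from Lemma~\ref{lemm:volume}.

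\smallskip
\emph{Step 3: the derived group.}
Let $G_1\to G$ be a simple factor of the simply connected cover of the derived
group. Let $\xi$ be a bounded square-integrable function on $[G]$ with mean zero
on each orbit of $G_1(\A)$. We prove that $I(\xi)\to0$.

The mixing theorem on each orbit, and dominated convergence, show that
$\pa{u\xi,\xi}\to0$ as $u\to\infty$ in $G_1(\A)$. Let
$K_1=\prod_{v\in S}G_1(\oo_v)$, and let $\xi_c$ be the average of $\xi$ under
$c^{-1}K_1c$. The functions $\psi$ and $\bh$ are left $K_1$-invariant, and $K_S$
normalizes $K_1$. We may therefore replace $\xi$ by $\xi_c$ in the part of $I(\xi)$
where $x_S\in K_Sc$. This part is $\ll\int|\xi_c(c^{-1}y)|\,d\sigma_c(y)$. Using
Step 2 and the Cauchy--Schwarz inequality on $\mathcal Z$, we obtain
\begin{equation}\label{eq:hecke}
\limsup|I(\xi)|\ll\eps\|\xi\|_\infty
+C_\eps\sum_{c\in K_S\backslash G(F_S)}w(c)\|\xi_c\|_2 .
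\end{equation}
The interchange of limit and sum is justified by Lemma~\ref{lemm:volume}, applied
to the complement of a finite union of cosets.

Let $n(c)$ be the number of $v\in S$ at which $c_v$ does not normalize
$G_1(\oo_v)$. A fixed compact subset of $G_1(\A)$ contains a proportion
$O(2^{-n(c)})$ of the group $c^{-1}K_1c$. Since $\|\xi_c\|_2^2$ is the mean of
$\pa{u\xi,\xi}$ over this group, it tends to $0$ as $n(c)\to\infty$.

If $\omega$ is the highest root of $G_1$, then $D_\omega\ne0$, so
$\pa{\omega,e_i}\ne0$ for some $i$. Each $v$ with $c_v\in K_ve_i(\varpi_v)K_v$ is then
counted by $n(c)$. For the normalized measure $\tau_X$ these events are
independent, with probabilities $\gg1/q_v$ by Lemma~\ref{lemm:local}. As
$\sum1/q_v=\infty$, the sum in~\eqref{eq:hecke} tends to $0$ when $S$ increases.
Since $\eps$ is arbitrary, $I(\xi)\to0$.

\smallskip
\emph{Step 4: characters.}
Apply Step 3 to each simple factor in turn. In~\eqref{eq:claim} we may then
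replace $\phi$ by its average under all the $G_1(\A)$. This is a continuous function
on the quotient $\mathcal A$ of $G(\A)$ by the closed subgroup generated by $G(F)$
and the images of the $G_1(\A)$. The group $\mathcal A$ is a quotient of
$T(\A)/T(F)$ in which the coroots are trivial, so $\mathcal A\to\mathfrak a$ is
proper. The points $x^{-1}g$ which occur thus lie in a fixed compact subset of
$\mathcal A$. By uniform approximation it is enough to prove~\eqref{eq:claim} for a
unitary character $\chi$ of $\mathcal A$.

If $\chi$ factors through $\mathfrak a$, then $\chi(x^{-1}g)$ is a function of
$\bh(x)-\bt$, and Lemma~\ref{lemm:volume} gives the result. Otherwise $\chi^1=0$,
and by Lemma~\ref{lemm:gen} some $\chi\circ e_i$ is non-trivial on the id\`eles of
norm $1$. Lemmas~\ref{lemm:local} and~\ref{lemm:volume}, applied to
$\psi\chi^{-1}$, give $I(\chi)\to0$.
\end{proof}

\section{The ascent theorem}\label{sec:ascent}

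In this section we assume (P) and prove Theorem~\ref{theo:ascent}.

\subsection{Cones}

Let $C'$ be the open cone of those $(\bt,\beta)\in\NN(Y)$ for which $\beta$ is
interior to $C(B)$, all $t_i>0$, and
$\pa{D_\omega,\bt}>\mu(\cV_\omega,\beta)$ for all $\omega\in\Omega$.

\begin{lemm}\label{lemm:cones}
\textup{a)} The interior of $C(Y)$ is contained in $C'$.

\textup{b)} If $E$ is an effective class on $Y$, then $\pa{E,\bh_Y}$ is bounded
below on the points of $\cT(F)$ above some dense open subset of $B$.
\end{lemm}
\begin{proof}
The map~\eqref{eq:inj} induces an injection
$\pi^*\cV_\omega\to V_\omega\otimes\cO_Y(D_\omega)$. If $\cF\subset\cV_\omega$ has
rank $k$, the class $kD_\omega-\pi^*\det\cF$ is therefore effective. Hence
$\pa{D_\omega,\bt}\ge\mu(\cV_\omega,\beta)$ on $C(Y)$. At an interior point the
inequality is strict, because we can move $\bt$ along $\NN(X)$, where $D_\omega$ is
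a non-zero linear form. The other conditions in a) are clear.

The connected group $G$ acts trivially on $\Pic Y$, so it preserves the base locus
of $E$. This locus thus meets $\cT$ in a union of fibres. Outside it, the height
is bounded below.
\end{proof}

\subsection{Summation over the base}

Let $\psi\in C(Y(\A))$, $\Theta\in C_c(\NN(Y))$ and $\varphi\in C_c(\R)$ be
non-negative. Put
\[\Sigma_L=L^{1-r_Y}\sum_{y\in U_Y}\frac{\psi(y)}{H_Y(y)}\,
\Theta\Big(\frac{\bh_Y(y)}L\Big)\,\varphi(\log H_Y(y)-L).\]
Let $\Pi\subset\NN(Y)$ be the hyperplane $\pa{-K_Y,\cdot}=1$. Integration along the
fibres of $\Pi\to\NN(B)$ gives a function $\Theta_*\in C_c(\NN(B))$.

\begin{lemm}\label{lemm:sum}
The contribution to $\Sigma_L$ of the fibre above $b$ vanishes unless
$|\bh_B(b)|\ll L$. It is at most
\[L^{-r_B}H_B(b)^{-1}\big(C\,\Theta_*(\bh_B(b)/L)+o(1)\big),\]
with $C$ independent of $\Theta$ and $b$. Let $\eta>0$, and suppose that
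$\delta(g_b,\bt)\ge\eta L$ whenever $(\bt,\bh_B(b))/L$ is within $\eta$ of the
support of $\Theta$. Then the contribution equals
\[L^{-r_B}H_B(b)^{-1}\Big(\tau_X(\psi\circ\iota_\sigma)\,
\Theta_*(\bh_B(b)/L)\int\varphi+o(1)\Big).\]
The error terms are uniform in $b$.
\end{lemm}
\begin{proof}
Extend $\Theta$ to a continuous function on $\R^m\times\NN(B)$ supported near its
original support. Choose $f\ge0$ in $C_c(\R^m)$ with $\int_{\NN(X)}f=1$. In the term
indexed by $y=\sigma g_b\gamma$, insert the factor
\[1=\int_{E_{g_b}}f(\bh(g_b\gamma)-\bt)\,d\bt.\]
Only those $\bt$ occur for which $|\bt|\ll L$ and
$s=\pa{\kappa,\bt}+\log H_B(b)-L$ is bounded. They form a region of volume
$O(L^{r_X-1})$. By~\eqref{eq:heights} and the upper bound of
Theorem~\ref{theo:fibre}, we may replace $\Theta(\bh_Y(y)/L)$ by
$\Theta((\bt,\bh_B(b))/L)$. The remaining sum over $\gamma$ is
$H_B(b)^{-1}\cN(g_b,\bt)$, for the test functions $\psi\circ\iota_\sigma$ and
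$\bs\mapsto f(\bs)\varphi(\pa{\kappa,\bs}+s)$. These vary in compact families. It
remains to apply Theorem~\ref{theo:fibre} and to integrate over $\bt$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:ascent}, a) and b)]
By the lemma and (P), the fibres above a negligible set contribute $o(1)$ to
$\Sigma_L$, and
\begin{equation}\label{eq:upper}
\limsup\Sigma_L\ll\int_\Pi\Theta .
\end{equation}
On $U_Y$ we have $|\bh_Y|\ll1+\log^+H_Y$, by (P), \eqref{eq:heights} and
$\kappa_i\ge1$. So the factor $\Theta$ may be omitted from $\Sigma_L$ if it equals
$1$ on a large ball. It follows that $O(e^LL^{r_Y-1})$ points have
$L-1\le\log H_Y\le L$. This gives the upper bound in a).

For a suitable line bundle $\cL$, each $\cV_\omega$ is a subbundle of a sum of
copies of $\cL$. Then $\ell(\cV_{\omega,b})\ge-\pa{\cL,\bh_B(b)}-O(1)$ for all $b$.
Take a class in $\NN(Y)$ above an interior point $\beta$ of $C(B)$, and add a large
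multiple of the class of a complete intersection curve in a fibre. After
rescaling, we get a point of $\Pi$ with $t_i>0$ and
$\pa{D_\omega,\bt}>\pa{\cL,\beta}$. If $\Theta$ is supported near this point, the
second part of the lemma applies to every $b$, and (P) gives
\begin{equation}\label{eq:limit}
\Sigma_L\longrightarrow\nu_Y(\psi)\int_\Pi\Theta\int_\R\varphi .
\end{equation}
This proves the lower bound in a).

Now assume (HN). If $\Theta$ is supported in $C'$, the second part of the lemma
applies to all $b$ outside a negligible set, so~\eqref{eq:limit} holds. By
Lemma~\ref{lemm:cones}~a), this covers the interior of $C(Y)$. Near a point outside
$C(Y)$, some effective class is negative. By Lemma~\ref{lemm:cones}~b), only fibres
above a proper closed subset then contribute, and $\Sigma_L\to0$. The boundary of
$C(Y)$ has measure zero in $\Pi$, and is controlled by~\eqref{eq:upper}. Hence, for
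every $\Theta$,
\[\Sigma_L\longrightarrow\nu_Y(\psi)\int_{\Pi\cap C(Y)}\Theta\int_\R\varphi .\]
Integration over $L$ gives (P) for $Y$. For the asymptotic formula, omit $\Theta$
and approximate $s\mapsto e^s\mathbf 1_{s\le0}$ by functions $\varphi$. The points
with $\log H_Y<L-R$ contribute $O(e^{-R})$ times the main order, by a).
\end{proof}

\begin{rema}\label{rema:cone}
Under (P) and (HN), the limit measure is positive on $C'\cap\Pi$ and vanishes
outside $C(Y)$. Thus $C(Y)$ is the closure of $C'$. This computes $\alpha(Y)$ from
the maximal slopes of finitely many vector bundles on $B$.
\end{rema}

\subsection{The converse}

\begin{proof}[Proof of Theorem~\ref{theo:ascent}, c)]
Suppose that~\eqref{eq:bad} holds on a non-negligible set $\cS$, for a bundle $\cE$
of rank $n$. We may assume that $\cE$ is globally generated. Take $G=\GL(n)$ and
$X=\PP(\mathrm{Mat}_n\oplus F)$, and let $\cT$ be the torsor of bases of $\cE^\vee$.
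Then $Y=\PP((\cE^\vee)^{\oplus n}\oplus\cO)$. We use coordinates $(t,\beta)$ on
$\NN(Y)$, where $t$ is the value on $\cO(1)$.

A section of $\cO(k)\otimes\pi^*\cL^{-1}$ is a map
$\cL\to\operatorname{Sym}^k(\cE^{\oplus n}\oplus\cO)$. In characteristic zero,
maximal slopes with respect to a movable class are additive under tensor
products~\cite{GKP}. Hence $C(Y)$ contains all $(t,\beta)$ with $\beta\in C(B)$ and
$t\ge\mu(\cE,\beta)$. On the other hand, a basis of $\cE_b^\vee$ does not vanish on a
shortest vector of $\cE_b$. By the product formula, its height satisfies
$t\ge-\ell(\cE_b)-O(1)$.

By a partition of unity we can find $\Theta=\Theta_1(t)\Theta_2(\beta)\ge0$,
non-zero, with support in the region where $\beta$ is interior to $C(B)$ and
\[\mu(\cE,\beta)<t<\mu(\cE,\beta)+\eps|\beta|,\]
such that, along a sequence of $L$, the set $\cS$ carries a positive proportion of
the sum in (P) for $\Theta_2$. Consider the sum in (P) for $Y$, $\Theta$ and
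$\psi=1$. For large $L$ the fibres above $\cS$ contribute nothing. For any $b$ and
fixed $R$, the part of the line $E_{g_b}$ where $|\delta(g_b,\bt)|\le R$ has bounded
length. So the three assertions of Theorem~\ref{theo:fibre} bound the contribution
of the fibre above $b$ by
\[L^{-r_B}H_B(b)^{-1}\Big(\tau_X(1)\,\Theta_2(\bh_B(b)/L)\int\Theta_1+o(1)\Big).\]
The lower limit of the sum is therefore smaller than $\nu_Y(1)\int_{C(Y)}\Theta$,
and (P) fails for $Y$.
\end{proof}

\section{Slopes at rational points}\label{sec:slopes}

We now prove Theorem~\ref{theo:bases}. After a twist, a vector bundle $\cE$ is a
subbundle of a trivial bundle $\cO^a$. The quotient is a subbundle of $\cL^{\oplus a'}$
for some very ample $\cL$. So we may assume that $\cE_b=\ker\Phi(b)\subset F^a$,
where $\Phi$ is a matrix of sections of $\cL$.

\subsection{Interpolation}

\begin{situ}
Let $G'$ be a connected linear group acting on $\mathbb A^n$ by affine maps. Choose
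a faithful representation of $G'$ whose coefficients include those of this action.
Let $R_k\subset F[G']$ be the space of polynomials of degree at most $k$ in these
coefficients. Let $\Phi$ be an $a'\times a$ matrix of polynomials on
$\mathbb A^n$. For $x\in F^n$, put
\[E(x)=\ker\Phi(x),\qquad
M_k(x)=\{s\in R_k^a\,;\,\Phi(yx)s(y)=0\text{ for all }y\in G'\}.\]
\end{situ}

The space $R_k$ is stable under translations, and its dimension is eventually
polynomial in $k$. A set $A\subset G'(F)$ is \emph{unisolvent} if the restriction map
$R_k\to F^A$ is bijective.

\begin{lemm}\label{lemm:interp}
Given $\eps,C>0$, there is $k$ with the following property. Let $A$ be unisolvent
for $R_k$, let $h\ge1$ and $\lambda\le Ch$, and let $x\in\oo^n$ have length at most
$e^{Ch}$. If $\ell(E(\gamma x))\le\lambda$ for all $\gamma\in A$, then
\[\ell(M_k(x))\le\lambda+\eps h+O_A(1).\]
\end{lemm}
\begin{proof}
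Choose non-zero vectors $w_\gamma\in E(\gamma x)\cap\oo^a$ of length
$\ll e^{\lambda/d}$. Let $(f_\gamma)$ be the basis of $R_k$ dual to the evaluations
on $A$. We look for an element of $M_k(x)$ of the form
\[s=\sum_{\gamma\in A}c_\gamma f_\gamma w_\gamma,\qquad c_\gamma\in\oo.\]
Let $k_0$ be the degree of $\Phi$. The coordinates of $\Phi(yx)s(y)$ belong to
$R_{k+k_0}$ and vanish on $A$. So the condition $s\in M_k(x)$ amounts to
$n'=a'(\dim R_{k+k_0}-\dim R_k)$ linear equations in the $\dim R_k$ unknowns
$c_\gamma$. After clearing a denominator which depends only on $A$, their
coefficients are integers of size $O_A(e^{C'h})$, where $C'$ is independent of $k$
and $A$. Siegel's lemma gives a non-zero solution with
\[\max|c_\gamma|\ll_A\exp\big(C'h\,n'/(\dim R_k-n')\big).\]
Since $n'/\dim R_k\to0$, this is $\ll_Ae^{\eps h/d}$ for large $k$. Finally $s\ne0$,
because $s(\gamma)=c_\gamma w_\gamma$.
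\end{proof}

\subsection{Flag varieties}

Let $B=G'/P$, with $G'$ split, semisimple and simply connected. Let $K'$ be a
standard maximal compact subgroup of $G'(\A)$, and use $K'$-invariant metrics. Then
$\bh_B$ extends to $G'(\A)/P(F)$: if $\mathcal W=G'\times^PW$, then
\[\pa{\det\mathcal W,\bh_B(kq)}=-\log|\det(q|W)|\qquad(k\in K',\ q\in P(\A)).\]

We first check (P). By the theory of Eisenstein series~\cite{FMT}, for $\cL$ in the
interior of the effective cone,
\[\lim_{s\to0^+}s^{r_B}\sum_{b\in B(F)}H_B(b)^{-1}e^{-s\pa{\cL,\bh_B(b)}}
=c\int_{C(B)}e^{-\pa{\cL,\beta}}\,d\beta .\]
Peyre \cite[\S6.2]{Pe1} proved that $c=\tau_B(1)$, and that the points ordered by
$H_B$ are equidistributed for $\tau_B$. The continuity theorem for Laplace
transforms gives (P) for $\psi=1$.

Fix $\Theta\ge0$. By Peyre's theorem and partial summation, any weak limit of the
measures on $B(\A)$ which occur in (P) has bounded density with respect to
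$\tau_B$. Under $\gamma\in G'(F)$, this limit and $\tau_B$ are multiplied by the same
function, namely the continuous extension of $H_B(b)/H_B(\gamma^{-1}b)$. The density
is thus a $P(\A)$-invariant function on $G'(F)\backslash G'(\A)$. By mixing it is
constant. This proves (P).

\begin{lemm}\label{lemm:homog}
Let $M\neq0$ be a $P$-stable subspace of a representation of $G'$. Then the bundle
$\cM=G'\times^PM$ satisfies the condition of \textup{(HN)}.
\end{lemm}
\begin{proof}
For $g\in G'(\A)/P(F)$ put
\[\Delta(g)=-\ell(g,M)-\max_W\frac{\pa{\det\mathcal W,\bh_B(g)}}{\dim W},\]
where $W$ runs through the non-zero $P$-stable subspaces of $M$. At a rational point
satisfying~\eqref{eq:bad} for $\cM$, we have $\Delta>\eps|\bh_B|$. Left
multiplication by a compact set changes $\Delta$ and $\bh_B$ by $O(1)$. For a small
neighbourhood $O$ of $1$, the sets $O\gamma P(F)$, $\gamma\in G'(F)/P(F)$, are
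disjoint copies of $O$. Hence the number of $b\in B(F)$ with
$|\bh_B(b)-\beta|\le1$ and $\Delta(b)>R$ is at most a constant times the volume of
\[\{g\in G'(\A)/P(F)\,;\,\bh_B(g)=\beta+O(1),\ \Delta(g)>R-O(1)\}.\]
Write $P=T'\ltimes J$, with $T'$ a split torus and $J$ as in
Corollary~\ref{coro:nondiv}. In the coordinates $g=kaj$, the measure is
$e^{\pa{-K_B,\bh_B(a)}}dk\,da\,dj$. By that corollary, the volume is
$o(e^{\pa{-K_B,\beta}})$ as $R\to\infty$, uniformly in $\beta$. Summing over unit
boxes of $\NN(B)$ proves the lemma.
\end{proof}

Let $\Gamma=G'(\oo)$. The next proof uses Furstenberg's correspondence principle.

\begin{lemm}\label{lemm:recur}
If $\cS\subset B(F)$ is not negligible, then for every $k$ there is a set
$A\subset\Gamma$, unisolvent for $R_k$, such that
$\bigcap_{\gamma\in A}\gamma^{-1}\cS$ is not negligible.
\end{lemm}
\begin{proof}
Choose $\Theta\ge0$ and a sequence of $L$ along which the measures in (P) give $\cS$
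a mass bounded away from $0$. Push them to the compact space
$B(F_\infty)\times2^\Gamma$ by
\[b\mapsto\big(b,\{\gamma\in\Gamma\,;\,\gamma b\in\cS\}\big),\]
and let $\lambda$ be a weak limit. By (P), its projection to $B(F_\infty)$ is
equivalent to Lebesgue measure. The group $\Gamma$ acts by
$\gamma(b,E)=(\gamma b,E\gamma^{-1})$. It multiplies $\lambda$ by positive functions
of $b$ alone, because $H_B(\gamma b)/H_B(b)$ extends continuously to $B(F_\infty)$.
So the conditional measures $\lambda_b$ on $2^\Gamma$ are equivariant.

For $E\subset\Gamma$, let $I(E)$ be the space of elements of $R_k$ vanishing on $E$.
This is an equivariant Borel map to the \emph{countable} set of $F$-subspaces of
$R_k$, on which $\Gamma$ acts by right translations. Let $\mathcal I_b$ be the finite
set of atoms of maximal mass of the image of $\lambda_b|_{\{E\ne\emptyset\}}$. It is
non-empty for a set of $b$ of positive measure, since $\lambda(1\in E)>0$.

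The group $G'(F_\infty)$ has an orbit of full measure in $B(F_\infty)^2$, whose
stabilizer contains a split maximal torus. By Moore's theorem~\cite{Zi}, $\Gamma$ is
ergodic on $B(F_\infty)^2$. The set of pairs $(b,b')$ with
$\mathcal I_b=\mathcal I_{b'}$ is invariant, and has positive measure by
countability. So $\mathcal I_b$ is almost everywhere equal to a non-empty finite
$\Gamma$-stable set.

An element $I$ of this set is stable under a subgroup of finite index of $\Gamma$,
hence under $G'$ by the Borel density theorem. Its members have a common zero, so
$I=0$. Thus, with positive probability, $E$ contains a unisolvent set. There are
countably many such sets, so one of them satisfies $\lambda(A\subset E)>0$. As this
event is open and closed, the lemma follows.
\end{proof}

\begin{proof}[Proof of \textup{(HN)} for flag varieties]
Suppose that~\eqref{eq:bad} holds on a non-negligible set $\cS$, whose heights we
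may take in an inner cone. Let $G'$ act on $\mathbb A^n=\mathrm H^0(B,\cL)^\vee$, and
view $\Phi$ as a matrix of linear forms. Choose $k$ by Lemma~\ref{lemm:interp}, for
$\eps/2$ and a large $C$, and then $A$ by Lemma~\ref{lemm:recur}.

Let $x_0$ lie above the base point of $B$, and let $M=M_k(x_0)$. For the action of
$G'$ on $R_k^a$ by right translations, $M$ is $P$-stable and $M_k(gx_0)=gM$. So the
spaces $M_k(x)$ are the fibres of $\cM=G'\times^PM$. Evaluation on $A$ embeds $\cM$
in $\bigoplus_{\gamma\in A}\gamma^*\cE$. Since $G'$ acts trivially on $\Pic B$, we get
$\mu(\cM,\cdot)\le\mu(\cE,\cdot)$ on $C(B)$.

Let $b\in\bigcap_{\gamma\in A}\gamma^{-1}\cS$ have large height. We have
$\bh_B(\gamma b)=\bh_B(b)+O(1)$ for $\gamma\in A$. Lemma~\ref{lemm:interp}, applied to
a short integral representative of $b$ with $h=|\bh_B(b)|$, gives
\[\ell(\cM_b)\le-\mu(\cM,\bh_B(b))-\tfrac\eps2|\bh_B(b)|+O(1).\]
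This holds on a non-negligible set, which contradicts Lemma~\ref{lemm:homog}.
\end{proof}

\subsection{Toric varieties}

Let $B$ be a smooth projective split toric variety. Apply Theorem~\ref{theo:fibre}
to its torus, with $X=B$ and $g=1$. Then $\delta(1,\bt)=\min t_i$, and $C(B)$ is
defined by $t_i\ge0$. Integration over $\bt$ gives (P).

Let $x_1,\dots,x_n$ be the Cox coordinates and $T_0$ the N\'eron--Severi torus, so
that $B$ is the quotient of an open subset of $\mathbb A^n$ by $T_0$. The entries of
$\Phi$ are homogeneous polynomials. For $\beta\in\NN(B)$, let $\beta_i$ be its value
on the divisor $x_i=0$, and put
\[Q(\beta)=\{x\in F_\infty^n\,;\,\text{$x_i$ has length at most }Ce^{\beta_i/d}\}.\]
For $C$ large, every $b\in U$ with $|\bh_B(b)-\beta|\le1$ has a lift in
$Q(\beta)\cap\oo^n$. Indeed, by compactness of the group of id\`ele classes of norm
$1$, a lift can be normalized by $T_0(F)$ so as to satisfy these bounds with bounded
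denominators. A fixed element of $T_0(F)$ then clears the denominators.

The box contains $\asymp e^{\pa{-K_B,\beta}}$ integral points. So (HN) follows from
the next lemma, and this completes the proof of Theorem~\ref{theo:bases}.

\begin{lemm}
As $\beta\to\infty$ in an inner cone, the proportion of $x\in Q(\beta)\cap\oo^n$
such that $\ell(E(x))<-\mu(\cE,\beta)-\eps|\beta|$ tends to $0$.
\end{lemm}
\begin{proof}
Call these points bad, and suppose that their proportion is at least $\eta>0$ along
a sequence. Let $G'=\mathbf G_a^n$ act by translations, and choose $k$ by
Lemma~\ref{lemm:interp} for $\eps/2$. By the Schwartz--Zippel lemma, there is a cube
in $\Z^n$ in which every subset of density $\eta/3$ contains a unisolvent set. All
sides of $Q(\beta)$ tend to infinity. By averaging, for a proportion at least
$\eta/3$ of the $x$, the point $x+y$ is bad for a proportion at least $\eta/3$ of the
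$y$ in the cube. For these $x$,
\begin{equation}\label{eq:toric}
\ell(M_k(x))\le-\mu(\cE,\beta)-\tfrac\eps2|\beta|+O(1).
\end{equation}

Let $M=M_k(0)$, and let $u(x)$ be the operator $s(y)\mapsto s(x+y)$ on $R_k^a$, with
its monomial basis. Then $M_k(x)=u(x)M$. For integral $x$, the operator $u(x)$
preserves the integral lattice, so $\ell(M_k(x))=\ell(u(x)_\infty,M)$. The right
side is defined for $x\in F_\infty^n$, and changes by $O(1)$ under bounded
translations. So it satisfies~\eqref{eq:toric} on a set of measure
$\gg\operatorname{vol}Q(\beta)$. This contradicts Lemma~\ref{lemm:nondiv}~a), with
weights $\xi=0$ and $(\beta_i)$, once we show that $\theta\ge-\mu(\cE,\beta)$.

The torus $T_0$ acts on $M$ by scaling the variables, and preserves $\deg$. So it
preserves the subspace $W_0$ of Lemma~\ref{lemm:nondiv}~b). Choose a monomial order
on the $y^\alpha$, and consider the span of $u(x)W_0$ over the field $F(x)$. Let
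$F_\alpha\subset F(x)^a$ be the space of coefficients of $y^\alpha$ in those elements
which have no smaller monomial. Its dimensions $k_\alpha$ add up to $\dim W_0$. The
identity $\Phi(x+y)s(y)=0$ shows that $F_\alpha\subset\ker\Phi(x)$. Since $F_\alpha$ is
$T_0$-invariant, it comes from a saturated subsheaf $\cF_\alpha\subset\cE$.

The Pl\"ucker vector $p_\alpha$ of $\cF_\alpha\subset\cO^a$ consists of coprime
homogeneous polynomials of class $-\det\cF_\alpha$. Using a basis in echelon form,
we see that the component of $u(x)\det W_0$ in
$\bigotimes_\alpha\bigwedge^{k_\alpha}(y^\alpha F(x)^a)$ is a non-zero multiple of
$\bigotimes p_\alpha$. By Gauss's lemma the multiplier is a polynomial. As the
$\beta_i$ are positive,
\[\theta\dim W_0\ge-\sum_\alpha\pa{\det\cF_\alpha,\beta}
\ge-\mu(\cE,\beta)\dim W_0.\qedhere\]
\end{proof}

\subsection{Examples}

In these examples $B$ is as in Theorem~\ref{theo:bases}.

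\begin{exem}[Frame bundles]
Let $\cE$ be any vector bundle of rank $n\ge2$ on $B$. Its frames define torsors
under $\GL(n)$ and $\mathrm{PGL}(n)$. We obtain $(*)$ for
$\PP(\cE^{\oplus n})$, for $\PP(\cE^{\oplus n}\oplus\cO)$, for the Grassmann bundle of
$n$-planes in $\cE\oplus\cO^n$, and for the bundle of complete collineations from
$\cO^n$ to $\cE$. If $\cE$ is symplectic, the same holds for the bundle of Lagrangian
subspaces of $\cE\oplus\cO^n$.
\end{exem}

\begin{exem}[Syzygy bundles]
Let $f=(f_0,f_1,f_2)$ be integral ternary forms of any degree $k\geq1$, without
common zero in $\PP^2$. The kernel $\cE$ of $f:\cO^3\to\cO(k)$ is stable of slope
$-k/2$, because the Koszul complex is exact. The variety
$Y=\PP(\cE^{\oplus2})\subset\PP^2\times\PP^5$ has anticanonical class $(3-2k,4)$. By
Remark~\ref{rema:cone}, $C(Y)$ is given by $\beta\ge0$ and $t\ge k\beta/2$, where
$\beta$ and $t$ are the degrees on the two factors. Hence $\alpha(Y)=1/12$.

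Consider the pairs $(x,A)$, where $x\in\Z^3$ is a primitive vector and $A$ is a
primitive integral $2\times3$ matrix of rank $2$, both taken up to sign, such that
\[Af(x)=0,\qquad \|A\|^4\,\|x\|^{3-2k}\le H.\]
Their number is asymptotic to $\frac1{12}\tau_Y(1)\,H\log H$.
\end{exem}

\begin{thebibliography}{CLT2}

\bibitem[BM]{BM} V.~Batyrev and Yu.~Manin, \emph{Sur le nombre des points rationnels
de hauteur born\'ee des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990), 27--43.

\bibitem[BT]{BT} V.~Batyrev and Yu.~Tschinkel, \emph{Manin's conjecture for toric
varieties}, J. Algebraic Geom. 7 (1998), 15--53.

\bibitem[CLT1]{CLT1} A.~Chambert-Loir and Yu.~Tschinkel, \emph{Torseurs
arithm\'etiques et espaces fibr\'es}, in: Rational points on algebraic varieties,
Progr. Math. 199, Birkh\"auser, 2001, 37--70.

\bibitem[CLT2]{CLT2} A.~Chambert-Loir and Yu.~Tschinkel, \emph{Fonctions z\^eta des
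hauteurs des espaces fibr\'es}, ibid., 71--115.

\bibitem[DRS]{DRS} W.~Duke, Z.~Rudnick and P.~Sarnak, \emph{Density of integer points
on affine homogeneous varieties}, Duke Math. J. 71 (1993), 143--179.

\bibitem[EM]{EM} A.~Eskin and C.~McMullen, \emph{Mixing, counting, and
equidistribution in Lie groups}, Duke Math. J. 71 (1993), 181--209.

\bibitem[FMT]{FMT} J.~Franke, Yu.~Manin and Yu.~Tschinkel, \emph{Rational points of
bounded height on Fano varieties}, Invent. Math. 95 (1989), 421--435.

\bibitem[GMO]{GMO} A.~Gorodnik, F.~Maucourant and H.~Oh, \emph{Manin's and Peyre's
conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. 41
(2008).

\bibitem[GKP]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Movable curves and
semistable sheaves}, Int. Math. Res. Not. (2016), 536--570.

\bibitem[KM]{KM} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and
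Diophantine approximation on manifolds}, Ann. of Math. 148 (1998), 339--360.

\bibitem[LR]{LR} B.~Lehmann and E.~Riedl, \emph{Restricted tangent bundles for general
free rational curves}, Int. Math. Res. Not. (2023).

\bibitem[MR]{MR} V.~Mehta and A.~Ramanathan, \emph{Semistable sheaves on projective
varieties and their restriction to curves}, Math. Ann. 258 (1982), 213--224.

\bibitem[MS]{MS} A.~Mohammadi and A.~Salehi Golsefidy, \emph{Translate of horospheres
and counting problems}, Amer. J. Math. 136 (2014).

\bibitem[Pe1]{Pe1} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les
vari\'et\'es de Fano}, Duke Math. J. 79 (1995), 101--218.

\bibitem[Pe2]{Pe2} E.~Peyre, \emph{Beyond heights: slopes and distribution of rational
points}, in: Arakelov geometry and Diophantine applications, Lecture Notes in
Math. 2276, Springer, 2021.

\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number
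theory}, Academic Press, 1994.

\bibitem[Sa]{Sa} J.-J.~Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes
alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981),
12--80.

\bibitem[STT]{STT} J.~Shalika, R.~Takloo-Bighash and Yu.~Tschinkel, \emph{Rational
points on compactifications of semi-simple groups}, J. Amer. Math. Soc. 20 (2007),
1135--1186.

\bibitem[St]{St} M.~Strauch, \emph{Arithmetic stratifications and partial Eisenstein
series}, in: Rational points on algebraic varieties, Progr. Math. 199,
Birkh\"auser, 2001.

\bibitem[ST]{ST} M.~Strauch and Yu.~Tschinkel, \emph{Height zeta functions of toric
bundles over flag varieties}, Selecta Math. 5 (1999), 325--396.

\bibitem[TTT]{TTT} R.~Takloo-Bighash, S.~Tanimoto and Yu.~Tschinkel, \emph{Manin's
conjecture for equivariant compactifications of algebraic groups and homogeneous
spaces}, arXiv:2612.37749.

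\bibitem[Zi]{Zi} R.~Zimmer, \emph{Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
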